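\documentclass{amsart}
\usepackage{amsmath,amssymb,geometry,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Conformal welding of fractional Brownian trees]{A counting bound for Gaussian trees with applications to the conformal welding of fractional Brownian trees}
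\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the real tree coded by a fractional Brownian bridge almost surely has a unique conformal welding, for every Hurst parameter $H\in(0,1)$. The case $H=\frac12$ is due to Lin and Rohde. The welding is a bi-H\"older embedding of the tree in the plane, and its biaccessible angles form a set of dimension $H$. The weldings exist for all $H$ simultaneously and depend continuously on $H$. For the Brownian tree, we deduce that there are no exceptional times under Ornstein--Uhlenbeck or heat equation dynamics. We also obtain an invariance principle for true trees with long memory. The main tool is a linear bound for the number of dyadic intervals that meet the balls around a point of the tree. Its proof does not use the Markov property.
\end{abstract}

\maketitle

\section{Introduction}

A continuous function $X$ on the circle codes a real tree: two points are identified if they are the ends of an excursion of $X$ above some level. The \emph{welding problem} asks for a conformal map on the exterior of the unit disc whose boundary values make exactly these identifications. A unique solution gives the tree a canonical shape in the plane. For the contour function of a finite plane tree, this shape is the \emph{true tree} of a Shabat polynomial, cf.\ \cite{Bis14}. For infinite trees, both existence and uniqueness are delicate, and regularity of $X$ alone does not decide them. For instance, a maximum at which $X$ behaves like $-|t|$ on one side and like $-t^2$ on the other leads to a gluing by a power map, which is a classical obstruction \cite{Oik61}. Lin and Rohde \cite{LR18,Lin19} characterized the identifications that are realized by dendrites whose complement is a John domain. They also proved that the Brownian continuum random tree has a unique welding, whose complement is a H\"older domain and which is the limit of uniformly random true trees. Weldings of quadratic laminations are studied in \cite{Hua25}, and random weldings of Jordan curves in \cite{AJKS11,She16}.\smallskip

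The Brownian tree belongs to the family of trees coded by fractional Brownian motion, whose metric properties were studied by Picard \cite{Pic08}. To our knowledge, the welding problem for this family was open for every Hurst parameter $H\neq\frac12$. The difficulty is that a small ball of the tree is made of pieces of the path that may be far apart in time. Their positions are selected by the path itself, so one can neither assume that the path is typical there nor afford a union bound over all positions. In the Brownian case the Markov property resolves this, but it has no direct counterpart for $H\ne\frac12$. Our first result, Theorem \ref{thm:count}, removes the obstacle. Around any point of the tree, count the dyadic intervals of length $2^{-k}$ that meet the ball of radius $2^{-kH}$, each weighted by the roughness of the path on it. We show that the sum of these counts over $k\le n$ is $O(n)$, uniformly in the point. The proof combines two observations. Each interval on which the path is not too rough offers a fixed chance to leave the ball for good, and Gaussian concentration shows that rough intervals are a minority in \emph{every} large connected family of dyadic intervals that contains $[0,1]$.\smallskip

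We then show that this bound alone implies existence and uniqueness of the welding, cf.\ Theorem \ref{thm:criterion}. This leads to our main results, Theorems \ref{thm:main} and \ref{thm:fbm}. \emph{For every $H\in(0,1)$, the tree coded by a fractional Brownian bridge almost surely has a unique welding. The resulting embedding of the tree and its inverse are H\"older continuous, and the angles that are identified with another angle form a set of Hausdorff dimension $H$.} In particular, different values of $H$ give different dendrites. The estimates are strong enough to hold simultaneously along H\"older families of Gaussian processes. Thus the weldings exist for all $H$ at once and vary continuously with $H$. For $H=\frac12$ we obtain a continuous process of dendrites when the coding function evolves by the stochastic heat equation, which does not follow from the almost sure statement in \cite{LR18}. Finally, Corollary \ref{cor:true} gives convergence of true trees whose contour functions have long memory.\smallskip

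Several ingredients are taken from earlier work. The scheme of approximating by finite trees, gaining conformal modulus on a positive proportion of scales, and deducing uniqueness from \cite{JS00} is that of \cite{LR18}, see also \cite{AJKS11}. We estimate the modulus by explicit test functions on the tree. Bounding the number of rough pieces of a Gaussian path through their total Cameron--Martin energy and Borell's inequality is an idea of Cass, Litterer and Lyons \cite{CLL13}; increments normalized by a power of the interval length are used for this purpose in \cite{GVR23}. The union bound over connected families is the one for greedy lattice animals \cite{CGGK93}.

\subsection*{Notation and basic definitions}

Functions on $\T=\R/\mathbb Z$ are identified with $1$-periodic functions. For $s,t\in\T$, $|s-t|$ is their distance on $\T$. We write $[X]_{\alpha,J}$ for the $\alpha$-H\"older seminorm of $X$ on an interval $J\subset\R$, and $[X]_\alpha=[X]_{\alpha,\R}$. The constants $c,C>0$ may change from line to line.

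Let $\cD_k$ be the set of closed dyadic subintervals $J=[a_J,b_J]$ of $[0,1]$ of length $|J|=2^{-k}$, and let $\cD=\bigcup_{k\ge0}\cD_k$. We call $k$ the \emph{generation} of $J$, and we also view $J$ as an arc of $\T$. An \emph{animal} is a finite subset of $\cD$ that contains $[0,1]$ and the parent of each of its other elements. The number of animals with $M$ elements is a Catalan number, hence at most $4^M$.

Let $\Lambda_J$ be the tent function on $J$ with value $1$ at the midpoint $m_J$. Given $H\in(0,1)$, every $X\in C(\T)$ has the Faber--Schauder expansion
\begin{equation}\label{eq:schauder}
X=X_0+\sum_{k\geq0}\sum_{J\in\cD_k}|J|^HZ_J\Lambda_J,\qquad Z_J=|J|^{-H}\Big(X_{m_J}-\frac{X_{a_J}+X_{b_J}}2\Big).
\end{equation}
Its partial sums are the dyadic interpolations of $X$. Finally, we set
\[
\cE(u,v)=\iint_{\T^2}\frac{(u(s)-u(t))(v(s)-v(t))}{|s-t|^2}\dd s\dd t,\qquad \cE(u)=\cE(u,u).
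\]
By Douglas' formula, the bounded harmonic extension of $e^{2\pi it}\mapsto u(t)$ to $\{|z|>1\}$ has Dirichlet integral at most $\cE(u)$.

\subsection*{Review on trees and weldings}

For $X\in C(\T)$, let $\check X(s,t)$ be the larger of the minima of $X$ on the two closed arcs from $s$ to $t$. Put
\[
d_X(s,t)=X_s+X_t-2\check X(s,t),\qquad B_X(t,h)=\{s\in\T: d_X(s,t)\le h\}.
\]
Then $d_X$ is a pseudometric, and the associated metric space is a compact real tree \cite{DLG05,Pic08}. We use the same letter for a point of $\T$ and its class in the tree. A function on $\T$ is \emph{$X$-invariant} if it is constant on classes. Clearly $d_X(s,t)\le2\osc_IX$ if $s,t$ lie in an arc $I$, and $|d_X-d_{X'}|\le4\|X-X'\|_\infty$. For $t_1,\dots,t_4$ in cyclic order,
\begin{equation}\label{eq:four}
d_X(t_1,t_2)+d_X(t_3,t_4)\le d_X(t_1,t_3)+d_X(t_2,t_4).
\end{equation}
To see this, cut the circle at a minimum of $X$ and let $x,y,z$ be the minima on the three consecutive gaps between the points. Then \eqref{eq:four} is one of the two inequalities $x\wedge y+y\wedge z\le x+z$ and $x\wedge y+y\wedge z\le x\wedge y\wedge z+y$. Consequently the function
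\begin{equation}\label{eq:gromov}
g_{t,y}(s)=\tfrac12\big(d_X(t,s)+d_X(t,y)-d_X(s,y)\big)
\end{equation}
increases from $0$ to $d_X(t,y)$ along each of the two arcs from $t$ to $y$. Its total variation is therefore $2d_X(t,y)$. It is also $1$-Lipschitz for $d_X$.

\begin{definition}
A \emph{welding} of $X$ is a continuous map $f\colon\{|z|\ge1\}\to\mathbb C$, univalent on $\{|z|>1\}$ with $f(z)=z+O(1/z)$ at infinity, whose boundary function $\gamma(t)=f(e^{2\pi it})$ satisfies
\[
\gamma(s)=\gamma(t)\iff d_X(s,t)=0.
\]
\end{definition}

The set $\gamma(\T)$ is then homeomorphic to the tree. It does not separate the plane, so $f$ maps $\{|z|>1\}$ onto $\mathbb C\setminus\gamma(\T)$. Koebe's theorem and Beurling's estimate for harmonic measure \cite{GM05} give
\begin{equation}\label{eq:beurling}
|\gamma|\le2,\qquad \diam\gamma(I)\ge c|I|^2\quad\text{for every arc }I,
\end{equation}
with a universal constant $c$.

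A compact set is \emph{removable} if every homeomorphism of the sphere that is conformal off the set is a M\"obius map. If $\gamma(\T)$ is removable, then $f$ is the only welding of $X$. Indeed, any other welding $\tilde f$ has the same fibres as $f$, so $\tilde f\circ f^{-1}$ is such a homeomorphism, and the normalization makes it the identity. If $\gamma$ is H\"older continuous, then so is $f$ near the circle, that is, the complement of $\gamma(\T)$ is a H\"older domain. The boundary of a H\"older domain is removable \cite{JS00} and has Hausdorff dimension less than $2$ \cite{JM95}.

A \emph{polygon} is a continuous piecewise affine function on $\T$ with finitely many pieces and nonzero slopes. The following fact is standard.

\begin{lemma}\label{lem:polygon}
Every polygon $P$ has a unique welding. If $u$ is continuous and $P$-invariant with $\cE(u)<\infty$, there is a continuous $U\in W^{1,2}_{\mathrm{loc}}(\mathbb C)$ with $U\circ\gamma=u$ and $\int_{\mathbb C}|\nabla U|^2\le\cE(u)$.
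\end{lemma}

\begin{proof}
Cut $\T$ wherever $P$ takes the same value as at one of its breakpoints. This gives $2m$ arcs, paired as the sides of the edges of a plane tree. The relation $d_P=0$ is generated by the affine, orientation reversing identifications of paired arcs. Every finite plane tree has a true form $\mathsf T=p^{-1}([-1,1])$, where $p$ is a polynomial with critical values in $\{\pm1\}$, cf.\ \cite{Bis14}. A suitable Riemann map $f_0$ onto its complement satisfies $p(f_0(z))=\frac12(z^m+z^{-m})$. It therefore realizes the same pairing by isometries between $2m$ equal arcs.

Let $\chi$ be the radial extension of the piecewise affine circle homeomorphism that takes our arcs to the corresponding equal arcs. It is quasiconformal. By the measurable Riemann mapping theorem, there is a quasiconformal homeomorphism $\Phi$ of $\mathbb C$ such that $f=\Phi\circ f_0\circ\chi$ is conformal and normalized. This is a welding. The set $\mathsf T$ is a finite union of analytic arcs, so $\mathsf T$ and $\Phi(\mathsf T)$ are removable and have zero area. In particular, the welding is unique.

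Define $U$ by requiring $U\circ f$ to be the harmonic extension of $u$. By invariance, $U$ is well defined and continuous. The function $U\circ\Phi$ has finite Dirichlet integral off $\mathsf T$, hence belongs to $W^{1,2}_{\mathrm{loc}}(\mathbb C)$. So does $U$, by quasiconformal invariance. The bound follows from conformal invariance of the Dirichlet integral.
\end{proof}

\section{A uniform counting bound}

Fix $0<\alpha<H_-\le H\le H_+<1$. For $X\in C(\T)$ we define
\begin{equation}\label{eq:N}
h_k=2^{-kH},\qquad R_J=|J|^{\alpha-H}[X]_{\alpha,J},\qquad N_k(t)=\sum_{\substack{J\in\cD_k\\ J\cap B_X(t,h_k)\ne\emptyset}}(1+R_J).
\end{equation}
Note that $\osc_JX\le R_J|J|^H$. Our goal is to bound $\sum_{k\le n}N_k(t)$ for the following class of processes. It contains the fractional Brownian bridge, cf.\ Lemma \ref{lem:fbm}.

\begin{assumption}\label{ass:one}
$X$ is a continuous Gaussian process on $\T$ with $X_0=0$. For some $\kappa\ge1$, its coefficients in \eqref{eq:schauder} satisfy $|\E Z_J|\le\kappa$ and
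\begin{equation}\label{eq:riesz}
\kappa^{-2}\sum_Jx_J^2\le\Var\Big(\sum_Jx_JZ_J\Big)\le\kappa^2\sum_Jx_J^2
\end{equation}
for every finitely supported real family $(x_J)_{J\in\cD}$.
\end{assumption}

Up to Proposition \ref{prop:fixed}, constants depend only on $\alpha$, $H_\pm$, $\kappa$ and the exponent $q$ below. For a family $z=(z_I)_{I\in\cD}$ and $J\in\cD_k$, put
\[
w_J(z)=\sum_{m\ge0}2^{-m(H-\alpha)}\max_{I\in\cD_{k+m},\,I\subset J}|z_I|.
\]

\begin{lemma}\label{lem:animal}
Let $Z$ be a Gaussian family with $|\E Z_J|\le\kappa$ that satisfies the upper bound in \eqref{eq:riesz}. For each $q>0$ there is $C$ such that, for every $n\geq1$, with probability at least $1-2^{-qn}$,
\[
\sum_{J\in\cA}w_J(Z)\le C\,\#\cA\qquad\text{for all animals $\cA$ with }\#\cA\ge n.
\]
\end{lemma}

\begin{proof}
Fix an animal with $M$ elements and let $F(z)=\sum_{J\in\cA}w_J(z)$. The maximum of $2^m$ of the variables $|Z_I|$ has expectation at most $C\sqrt{m+1}$, so $\E F(Z)\le CM$. For fixed $m$, distinct intervals $J$ have disjoint sets of descendants $m$ generations below them. By the Cauchy--Schwarz inequality,
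\[
F(z)\le\sum_{m\ge0}2^{-m(H-\alpha)}\sqrt M\,\|z\|_{\ell^2}\le C\sqrt M\,\|z\|_{\ell^2}.
\]
As $F$ is a seminorm, it is $C\sqrt M$-Lipschitz on $\ell^2$. An $L$-Lipschitz function of a Gaussian vector with covariance at most $\kappa^2\mathrm{Id}$ exceeds its mean by $y$ with probability at most $\exp(-y^2/(2\kappa^2L^2))$ \cite{Led01}. Applying this to finitely many coordinates and using monotone convergence, we get
\[
\P\big(F(Z)>(C+x)M\big)\le e^{-cx^2M}.
\]
It remains to choose $x$ so large that $\sum_{M\ge n}4^Me^{-cx^2M}\le2^{-qn}$ for all $n\ge1$.
\end{proof}

Now fix $t\in\T$ and $n\ge1$. Let $\Gamma_k$ be the connected component of $t$ in $\{X\ge X_t-4h_k\}\subset\T$. Let $\cA_k$ consist of the intervals in $\cD_k$ that meet
\[
\Gamma_k\cap\{X\le X_t+4h_k\}.
\]
These sets contain $B_X(t,4h_k)$ and decrease with $k$. Hence $\cA(t,n)=\bigcup_{k=0}^n\cA_k$ is an animal with more than $n$ elements. Since $\Gamma_k$ is an arc or the whole circle, at most two elements of $\cA_k$ are not contained in $\Gamma_k$.

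The weights $w_J$ do not see the increment of $X$ across $J$. For $H>\frac12$ these increments are too strongly correlated to be treated as in Lemma \ref{lem:animal}. On the particular animal $\cA(t,n)$, however, they can be bounded deterministically.

\begin{lemma}\label{lem:slope}
For every $X\in C(\T)$, with $\cA=\cA(t,n)$ and $w_J=w_J(Z)$,
\[
\sum_{J\in\cA}R_J\le C\sum_{J\in\cA}(1+w_J).
\]
\end{lemma}

\begin{proof}
Let $\ell_J$ be the affine function that agrees with $X$ at the ends of $J$, and let $s_J=|J|^{-H}|X_{b_J}-X_{a_J}|$. On $J$ we have $X-\ell_J=\sum_{I\subset J}|I|^HZ_I\Lambda_I$. One generation of this sum has supremum norm at most $|I|^H\max|Z_I|$ and $\alpha$-H\"older seminorm at most $2|I|^{H-\alpha}\max|Z_I|$. Therefore
\begin{equation}\label{eq:Rsw}
\sup_J|X-\ell_J|\le w_J|J|^H,\qquad R_J\le s_J+2w_J.
\end{equation}
Put $\lambda=2^{H-1}<1$. We have $s_{[0,1]}=0$, and $s_{J'}\le\lambda s_J+2w_J$ if $J'$ is a child of $J$. Let $\cA'$ be the set of intervals with both children in $\cA$. Summing over $J'\in\cA$ gives
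\begin{equation}\label{eq:branch}
(1-\lambda)\sum_{J\in\cA}s_J\le\sum_{J\in\cA'}s_J+4\sum_{J\in\cA}w_J.
\end{equation}

Let $J\in\cA'\cap\cD_k$ with $J\subset\Gamma_k$. On one of its children we have $\ell_J\ge\ell_J(m_J)$, and this child contains a point where $X\le X_t+4h_k$. Thus $\ell_J(m_J)\le X_t+(4+w_J)h_k$. The lower of the two endpoint values is $\ell_J(m_J)-\frac12s_Jh_k$, and it is at least $X_t-4h_k$. Hence $s_J\le16+2w_J$.

The other elements of $\cA'$ contribute at most $2\sum_{k\le n}\sigma_k$, where $\sigma_k=\max_{J\in\cA_k}s_J$. Since $\sigma_0=0$ and $\sigma_{k+1}\le\lambda\sigma_k+2\sum_{J\in\cA_k}w_J$, this is at most $C\sum_{J\in\cA}w_J$. The claim follows from \eqref{eq:Rsw} and \eqref{eq:branch}.
\end{proof}

\begin{proposition}\label{prop:fixed}
Let Assumption \ref{ass:one} hold. For each $q>0$ there is $C$ such that, for all $t\in\T$ and $n\ge1$,
\[
\P\Big(\sum_{J\in\cA(t,n)}(1+R_J)>Cn\Big)\le4\cdot2^{-qn}.
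\]
\end{proposition}

\begin{proof}
The statement concerns only the law of $X$. By \eqref{eq:riesz}, we may therefore assume that $Z=Y+\kappa^{-1}\xi$, where the $\xi_J$ are independent standard normal variables and $Y$ is an independent Gaussian family. Lemma \ref{lem:animal} applies to both $Z$ and $Y$, and $|Y_J|\le w_J(Y)$. Write $\cA=\cA(t,n)$. By Lemma \ref{lem:slope}, there is a constant $A$ such that, with probability at least $1-2\cdot2^{-qn}$,
\begin{equation}\label{eq:A}
\sum_{J\in\cA}(4+R_J+|Y_J|)\le\frac A2\,\#\cA.
\end{equation}

Consider the dyadic arcs of generation at most $n$ that do not contain $t$, and lift them to subintervals of $(t,t+1)$. Call such an interval $J$, of generation $k$, a \emph{forward trial} if
\begin{equation}\label{eq:trial}
\min_{[t,a_J]}X\ge X_t-4h_k\qquad\text{and}\qquad\frac{X_{a_J}+X_{b_J}}2+h_kY_J\le X_t+Ah_k.
\end{equation}
\emph{Backward trials} are defined in the same way with $[b_J,t+1]$ in place of $[t,a_J]$. Let $T_+$ and $T_-$ be the numbers of forward and backward trials.

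Suppose that $J\in\cA_k$ is contained in $\Gamma_k$, does not contain $t$, and satisfies $4+R_J+|Y_J|\le A$. Then $J$ is joined to $t$ within $\Gamma_k$ in one of the two directions, and $X\le X_t+(4+R_J)h_k$ on $J$. So $J$ is a trial. The first two requirements exclude at most four intervals per generation. On the event \eqref{eq:A}, the third excludes at most half of $\cA$. On this event,
\begin{equation}\label{eq:half}
\tfrac12\#\cA\le4(n+1)+T_++T_-.
\end{equation}

We now bound $T_+$. Condition on $Y$ and on all $\xi_I$ for which $I$ contains $t$ or has generation larger than $n$. Reveal the remaining variables $\xi_J$ in increasing order of $a_J$, and for equal $a_J$ in decreasing order of $|J|$. Before $\xi_J$ is revealed, the path on $[t,a_J]$ is known, because the tents that are still unrevealed vanish there. The value $X_{b_J}$ is known too, because it involves only strict ancestors of $J$. Thus we know whether $J$ is a forward trial, while $\xi_J$ is still standard normal.

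Call a forward trial a \emph{success} if $\xi_J<-\kappa(A+4)$. This has conditional probability $p>0$ depending only on $\kappa$ and $A$. At a success of generation $k$ we have $X_{m_J}<X_t-4h_k$. By \eqref{eq:trial}, no later interval of that generation is a forward trial. Hence the number $S$ of successes is at most $n$. Attach to each forward trial the factor $(1-p/2)^{-1}$, halved in case of success. Each factor has conditional mean one, so
\[
1=\E\big[2^{-S}(1-p/2)^{-T_+}\big]\ge2^{-n}\,\E\big[(1-p/2)^{-T_+}\big].
\]
By Markov's inequality, $\P(T_+>Cn)\le2^{-qn}$ for large $C$. The mirror image of the argument gives the same bound for $T_-$. We conclude with \eqref{eq:half} and \eqref{eq:A}.
\end{proof}

Since $q$ is arbitrary, the estimate can be made uniform in $t$ and in additional parameters. A single process corresponds to $m=0$ in the next assumption.

\begin{assumption}\label{ass:family}
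Let $\Theta=[0,1]^m$ and let $H\colon\Theta\to(0,1)$ be H\"older continuous. The field $(X^\theta_t)_{\theta\in\Theta,\,t\in\T}$ is Gaussian, and each $X^\theta$ satisfies Assumption \ref{ass:one} with exponent $H(\theta)$ and a common $\kappa$. For some $\varepsilon>0$,
\[
\E|X^\theta_t-X^{\theta'}_t|^2\le C|\theta-\theta'|^\varepsilon\qquad\text{for all }t,\theta,\theta'.
\]
\end{assumption}

Minkowski's inequality in \eqref{eq:schauder} gives
\[
\|X^\theta_t-X^\theta_s\|_{L^2}\le C\sum_k2^{-kH(\theta)}\min(1,2^k|t-s|)\le C|t-s|^{H(\theta)}.
\]
By Kolmogorov's theorem, there is $0<\delta<\min H$ such that the field has a jointly $\delta$-H\"older version whose H\"older constant $\Xi$ has moments of all orders. We work with this version and take $\alpha=\delta/2$.

\begin{theorem}\label{thm:count}
Let Assumption \ref{ass:family} hold and let $q>0$. There are constants $K,C$ and a random integer $n_0\ge1$ with $\P(n_0>n)\le C2^{-qn}$ such that
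\[
\sum_{k=1}^nN^\theta_k(t)\le Kn\qquad\text{for all }\theta\in\Theta,\ t\in\T,\ n\ge n_0.
\]
Here $N_k^\theta$ is given by \eqref{eq:N} for the function $X^\theta$ and the exponent $H(\theta)$.
\end{theorem}

\begin{proof}
Choose a $2^{-6n/\delta}$-net of $\Theta\times\T$ with at most $C2^{6(m+1)n/\delta}$ points. Apply Proposition \ref{prop:fixed} with exponent $q+6(m+1)/\delta$ at each of them. Outside an event of probability $C2^{-qn}$, the sum in that proposition is at most $C_1n$ at all net points, and $\Xi\le2^n$.

Given $(\theta,t)$, let $(\theta',t')$ be a nearest net point, and mark the quantities belonging to $\theta'$ with a prime. The increment of $X-X'$ between $a$ and $b$ is at most $2\Xi\min(|a-b|,|\theta-\theta'|)^\delta$. For $n$ larger than a deterministic constant, we thus have
\[
[X-X']_\alpha\le2^{-n},\qquad\sup_s|d_X(t,s)-d_{X'}(t',s)|\le2^{-n},\qquad|H-H'|\le1/n.
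\]
For $k\le n$ and $J\in\cD_k$, it follows that $B_X(t,h_k)\subset B_{X'}(t',4h_k')$ and $1+R_J\le2(1+R_J')$. Hence $\sum_{k=1}^nN_k^\theta(t)\le2C_1n$. Summing the exceptional probabilities over $n$ proves the theorem.
\end{proof}

\section{Energy estimates}

This section is deterministic. We first explain how invariant functions of small energy control the welding of a polygon. This is the usual length--area argument.

\begin{lemma}\label{lem:plane}
Let $P$ be a polygon whose welding has boundary function $\gamma$. Let $E,F\subset\T$ be such that $\gamma(E)$ and $\gamma(F)$ are continua of diameter at least $r>0$. Let $u$ be continuous and $P$-invariant, with $u=0$ on $E$ and $u=M>0$ on $F$. Then, with a universal constant $C$,
\begin{align}
M^2\log\frac r{2|\gamma(s)-\gamma(t)|}&\le2\pi\,\cE(u)\qquad\text{for }s\in E,\ t\in F,\label{eq:sep}\\
M^2&\le C\,\cE(u)\log\frac{16}r.\label{eq:small}
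\end{align}
\end{lemma}

\begin{proof}
We may assume that $D=\cE(u)<\infty$. Let $U$ be given by Lemma \ref{lem:polygon}. For $w\in\mathbb C$, let $O_w(\rho)$ and $A_w(\rho)$ be the oscillation and the mean of $U$ on the circle of radius $\rho$ around $w$. The Cauchy--Schwarz inequality in polar coordinates gives
\begin{equation}\label{eq:polar}
\int_0^\infty O_w(\rho)^2\,\frac{\mathrm d\rho}\rho\le2\pi D,\qquad|A_w(\rho)-A_w(\rho')|^2\le\frac D{2\pi}\Big|\log\frac\rho{\rho'}\Big|.
\end{equation}
Every circle around $\gamma(s)$ with radius between $|\gamma(s)-\gamma(t)|$ and $r/2$ meets both continua. This proves \eqref{eq:sep}.

Next let $w$ belong to one of the two continua, and recall that $|w|\le2$ and $r\le4$. By \eqref{eq:polar}, some $\rho_0\in(r/4,r/2)$ has $O_w(\rho_0)\le C\sqrt D$. This circle meets the continuum, so $|A_w(\rho_0)-U(w)|\le C\sqrt D$. By \eqref{eq:polar} again, the mean of $U$ on $\{3<|z-w|<4\}$ is within $C(D\log(16/r))^{1/2}$ of $U(w)$. By the Poincar\'e inequality, it is also within $C\sqrt D$ of the mean of $U$ on $\{|z|<6\}$. Comparing a point of $\gamma(E)$ with a point of $\gamma(F)$ gives \eqref{eq:small}.
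\end{proof}

For a continuous $v$ with total variation $V$ and modulus of continuity $\omega$, we have
\begin{equation}\label{eq:energy}
\cE(v)=2\int_0^{1/2}\int_\T\frac{|v(s+\tau)-v(s)|^2}{\tau^2}\dd s\dd\tau\le2\int_0^{1/2}\frac{\omega(\tau)\min(V\tau,2\|v\|_{L^1})}{\tau^2}\dd\tau.
\end{equation}
Thus bounded variation and an arbitrarily small H\"older exponent give finite energy. For this reason we build test functions from \eqref{eq:gromov}, rather than from the distance to a point, which is as rough as the coding function.

\begin{proposition}\label{prop:lower}
For $\alpha\in(0,1)$ there are $b,c>0$ such that the welding of every polygon $P$ satisfies
\[
|\gamma(s)-\gamma(t)|\ge c\,\big(d_P(s,t)/[P]_\alpha\big)^b\qquad\text{for all }s,t\in\T.
\]
\end{proposition}

\begin{proof}
Assume $d=d_P(s,t)>0$ and put $\ell=(d/(6[P]_\alpha))^{1/\alpha}\le\frac12$. Let $v=\psi(g_{s,t}/d)$, where $\psi$ is $0$ on $[0,\frac13]$, is $1$ on $[\frac23,1]$, and is affine in between. Then $v$ is $P$-invariant, with $V=2$ and $\omega(\tau)\le\min(1,(\tau/\ell)^\alpha)$. By \eqref{eq:energy}, $\cE(v)\le4/\alpha+4\log(1/\ell)$. Arcs of length $\ell$ have $d_P$-diameter at most $d/3$, so $v=0$ on $[s,s+\ell]$ and $v=1$ on $[t,t+\ell]$. By \eqref{eq:beurling}, we can apply \eqref{eq:sep} with $r=c\ell^2$. This yields $|\gamma(s)-\gamma(t)|\ge c\ell^{2+8\pi}$.
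\end{proof}

For the opposite inequality we need cutoff functions with bounded energy.

\begin{lemma}\label{lem:cutoff}
Let $P\in C(\T)$, $t\in\T$, $k\ge1$, $h>0$ and $L\ge1$. Suppose that $B_P(t,h)$ is covered by at most $L$ intervals of $\cD_k$, on each of which
\[
|P_a-P_b|\le Lh\,(2^k|a-b|)^\alpha.
\]
Then there is a continuous $P$-invariant function $v\colon\T\to[0,1]$ with $v=1$ on $B_P(t,h/4)$, $v=0$ outside $B_P(t,h)$, and $\cE(v)\le C$. Moreover, the distance in $\T$ between $B_P(t,h/8)$ and $\{v<1\}$ is at least $c2^{-k}$. The constants depend only on $L$ and $\alpha$.
\end{lemma}

\begin{proof}
Divide each covering interval into $\lceil(4L)^{1/\alpha}\rceil$ equal pieces. Each piece has $d_P$-diameter at most $h/2$. Choose a point of $B_P(t,h)$ in each piece that meets this ball, and let $S$ be the set of chosen points. Put
\[
g=\max_{y\in S}g_{t,y}.
\]
This function is $1$-Lipschitz for $d_P$, satisfies $g\le d_P(t,\cdot)$, and has total variation at most $2h\,\#S$.

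Suppose that $d_P(t,s)\ge h$. Let $s'$ be at distance $h$ from $t$ on the geodesic from $t$ to $s$, and choose $y\in S$ with $d_P(y,s')\le h/2$. Then $d_P(t,y)\ge h/2$ and $d_P(s,y)\le d_P(t,s)-h/2$. Therefore $g(s)\ge h/2$.

Define $v=\psi(g/h)$, where now $\psi$ is $1$ on $[0,\frac14]$, is $0$ on $[\frac12,\infty)$, and is affine in between. Then $v$ takes the required values, $V\le8\,\#S$, and $\|v\|_{L^1}\le L2^{-k}$. Both $v$ and $\min(d_P(t,\cdot)/h,1)$ are $(4/h)$-Lipschitz for $d_P$, and both are constant on each interval of $\cD_k$ that is not in the cover. Hence both have modulus of continuity at most $\min(1,16L(2^k\tau)^\alpha)$. For $v$, this and \eqref{eq:energy} give $\cE(v)\le C$. For the second function, it gives the assertion on the distance.
\end{proof}

\section{Existence, uniqueness and continuity of weldings}

We now add up the cutoff functions over many scales. The outcome is a sufficient condition for weldability in terms of the coding function alone.

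\begin{theorem}\label{thm:criterion}
Let $0<\alpha<H<1$ and let $X\in C(\T)$ with $[X]_\alpha<\infty$. Assume that, for some $K$ and $n_0\geq1$,
\begin{equation}\label{eq:crit}
\sum_{k=1}^nN_k(t)\le Kn\qquad\text{for all }t\in\T,\ n\ge n_0.
\end{equation}
Then the following statements hold.
\begin{itemize}
\item[(i)] $X$ has a unique welding $f$. There are $b,\beta,c,C>0$, depending only on $\alpha$ and $K$, such that
\begin{equation}\label{eq:bi}
c\,\big(d_X(s,t)/[X]_\alpha\big)^b\le|\gamma(s)-\gamma(t)|\le C\big(2^{n_0}d_X(s,t)\big)^\beta\qquad\text{for all }s,t\in\T.
\end{equation}
The dendrite $\gamma(\T)$ bounds a H\"older domain. In particular, it is removable and has Hausdorff dimension less than $2$.
\item[(ii)] If polygons $P_i$ converge uniformly to $X$ and $\sup_i[P_i]_\eta<\infty$ for some $\eta>0$, then their weldings converge uniformly to $f$.
\item[(iii)] The set of biaccessible angles $\mathcal B=\{t:\gamma(t)=\gamma(s)\text{ for some }s\ne t\}$ has Hausdorff dimension $H$.
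\end{itemize}
\end{theorem}

\begin{proof}
Condition \eqref{eq:crit} forces $K\ge1$ and excludes constant $X$. A sequence as in (ii) exists with $\eta=\alpha$: take the dyadic interpolations of $X$ and add small multiples of $\Lambda_{[0,1]}$ to make all slopes nonzero. Let $P_i$ be any sequence as in (ii), with weldings $f_i$ and boundary functions $\gamma_i$. Put $\alpha'=\frac12\min(\alpha,\eta)$. By interpolation, $[P_i-X]_{\alpha'}\to0$. The constants below depend only on $\alpha'$ and $K$.\smallskip

\emph{Step 1: Small balls have small images.} We claim that, for $t\in\T$ and $n\ge n_0$,
\begin{equation}\label{eq:diam}
\limsup_{i\to\infty}\diam\gamma_i\big(B_X(t,h_n/9)\big)\le C2^{-\beta n}.
\end{equation}
By \eqref{eq:beurling}, we may assume that $n$ exceeds a constant. Then \eqref{eq:crit} shows that the set
\[
G=\{1\le k\le n: N_k(t)\le2K,\ 2^k\ge4K\}
\]
has at least $n/4$ elements. Let $P=P_i$ with $i$ large. Then $B_X(t,h_n/9)\subset B_P(t,h_n/8)$, and $B_P(t,h_k/2)\subset B_X(t,h_k)$ for all $k\le n$. Since $\alpha'\le\alpha$, we also have
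\[
|P_a-P_b|\le(1+R_J)h_k(2^k|a-b|)^{\alpha'}\qquad\text{for }a,b\in J\in\cD_k,\ k\le n.
\]
For $k\in G$, Lemma \ref{lem:cutoff} thus applies with $h=h_k/2$, $L=4K$ and exponent $\alpha'$. Call the resulting function $v_k$, and let $u=\sum_{k\in G}v_k$.

Let $j,k\in G$ with $k-j\ge3/\alpha'$, so that $h_k\le h_j/8$. The set $\{v_k>0\}$ has measure at most $2K2^{-k}$, and its distance to $\{v_j<1\}$ is at least $c2^{-j}$. The integrand of $\cE(v_j,v_k)$ vanishes unless one of its two variables lies in the first set and the other in the second. Hence
\[
|\cE(v_j,v_k)|\le4K2^{-k}\int_{|\tau|\ge c2^{-j}}\frac{\mathrm d\tau}{\tau^2}\le C2^{-(k-j)}.
\]
For the other pairs, $|\cE(v_j,v_k)|\le C$ by the Cauchy--Schwarz inequality. It follows that $\cE(u)\le Cn$.

We have $u=\#G$ on $F=B_P(t,h_n/8)$. The set $\gamma_i(F)$ is a continuum, being the image of a ball of the tree. For $k=\min G$, the function $u$ vanishes outside at most $2K$ intervals of $\cD_k$, whose total length is at most $\frac12$. So it vanishes on an arc $E$ of length $1/(4K)$. Now \eqref{eq:small} gives
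\[
\min\big(\diam\gamma_i(E),\diam\gamma_i(F)\big)\le16e^{-cn}.
\]
The first diameter is bounded below by \eqref{eq:beurling}. For large $n$ the minimum is therefore the second one, which proves \eqref{eq:diam}.\smallskip

\emph{Step 2: Proof of (i) and (ii).} Each set $B_X(t,h_n/9)$ is a neighbourhood of $t$ in $\T$. By \eqref{eq:diam}, the continuous functions $\gamma_i$ are equicontinuous. Every subsequence has a further subsequence along which they converge uniformly. By the maximum principle, the $f_i$ then converge uniformly to a continuous map $f$. This map is normalized, and it is univalent on $\{|z|>1\}$ by Hurwitz's theorem.

Proposition \ref{prop:lower}, with exponent $\alpha'$, gives the lower bound in \eqref{eq:bi}, because $[X]_{\alpha'}\le[X]_\alpha$. For the upper bound, put $d=d_X(s,t)$. If $d=0$, let $n\to\infty$ in \eqref{eq:diam}. If $0<d\le h_{n_0}/9$, apply \eqref{eq:diam} with the largest $n$ such that $d\le h_n/9$; this $n$ satisfies $2^{-n}\le18d$. If $d>h_{n_0}/9$, then $2^{n_0}d>1/9$ and it suffices to use $|\gamma|\le2$.

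By \eqref{eq:bi}, $f$ is a welding of $X$ and $\gamma$ is H\"older continuous. So $\gamma(\T)$ is removable and the welding is unique. All subsequential limits therefore agree, which proves (ii). The choice $\eta=\alpha$ gives constants that depend only on $\alpha$ and $K$.\smallskip

\emph{Step 3: Proof of (iii).} Suppose that $s\ne t$ and $d_X(s,t)=0$. Choose rational points $x,y$, one in each of the two open arcs between $s$ and $t$. By \eqref{eq:four}, $d_X(x,t)+d_X(t,y)\le d_X(x,y)$, so $t$ lies on the geodesic from $x$ to $y$. This geodesic is covered by $O(2^{nH})$ balls of radius $h_n$. By \eqref{eq:crit}, each of them meets at most $Kn$ intervals of $\cD_n$. Since there are countably many pairs $x,y$, we obtain $\dim\mathcal B\le H$.

Condition \eqref{eq:crit} also gives $\osc_JX\le Knh_n$ for all $J\in\cD_n$ with $n\ge n_0$. Thus $X$ is H\"older continuous of every order less than $H$. For $\min X<y<\max X$, the component of $\{X\ge y\}$ that contains a given maximum point has two distinct endpoints, which are identified. Hence $X(\mathcal B)$ contains an interval, and $\dim\mathcal B\ge H$.
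\end{proof}

We can now state the main result for Gaussian trees.

\begin{theorem}\label{thm:main}
Let Assumption \ref{ass:family} hold. Almost surely, for all $\theta\in\Theta$ simultaneously, $X^\theta$ has a unique welding $f^\theta$, and the conclusions of Theorem \ref{thm:criterion} hold with $H=H(\theta)$. The map $(\theta,z)\mapsto f^\theta(z)$ is continuous. For each $p\ge1$ there are constants $b,\beta>0$ and a random variable $Q\in L^p$ such that
\begin{equation}\label{eq:main}
\big(d_{X^\theta}(s,t)/Q\big)^b\le|\gamma^\theta(s)-\gamma^\theta(t)|\le\big(Q\,d_{X^\theta}(s,t)\big)^\beta\qquad\text{for all }\theta,s,t.
\end{equation}
\end{theorem}

\begin{proof}
Apply Theorem \ref{thm:count} with $q>2p$, and then Theorem \ref{thm:criterion}. Since $[X^\theta]_\alpha\le\Xi$, we get \eqref{eq:main} with $Q=C2^{n_0}(1+\Xi)\in L^p$. In particular, the functions $\gamma^\theta$ are equicontinuous. If $\theta_i\to\theta$, then every subsequential limit of $f^{\theta_i}$ is univalent and normalized, and it satisfies \eqref{eq:main} for $X^\theta$. It is thus a welding of $X^\theta$ and equals $f^\theta$. This proves continuity. The same argument shows that $f^\theta$ is a continuous function of $X^\theta$ on each event $\{Q\le j\}$, so it is measurable.
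\end{proof}

\section{Applications}

It remains to check our assumptions for fractional Brownian motion. We do this first and then discuss some consequences.

\subsection{Fractional Brownian motion}

Let $W^1,W^2$ be independent Brownian motions. For $H\in(0,1)$, put
\begin{equation}\label{eq:fbm}
B^H_t=\int_0^\infty\frac{\cos(t\xi)-1}{\xi^{H+1/2}}\dd W^1_\xi+\int_0^\infty\frac{\sin(t\xi)}{\xi^{H+1/2}}\dd W^2_\xi,\qquad X^H_t=B^H_t-tB^H_1\quad(0\le t\le1).
\end{equation}
Then $B^H$ is a positive multiple of standard fractional Brownian motion, and $X^H$ is the corresponding bridge. The multiple does not affect the welding problem. The Faber--Schauder coefficients of $B^H$ were studied in \cite{CKR93}. The next lemma is a form of the known Riesz basis property of this system in Sobolev spaces of order $H+\frac12$. We include a proof to have uniform constants.

\begin{lemma}\label{lem:fbm}
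The process $X^H$ satisfies Assumption \ref{ass:one}, with $\kappa$ bounded for $H$ in compact subsets of $(0,1)$.
\end{lemma}

\begin{proof}
The coefficients $Z_J$ are centred and do not see the linear term in \eqref{eq:fbm}. For a finitely supported family $(x_J)$, define on $\R$
\[
\mu_k=2^{kH}\sum_{J\in\cD_k}x_J\big(\delta_{m_J}-\tfrac12\delta_{a_J}-\tfrac12\delta_{b_J}\big),\qquad\varphi_k=2^{-kH}\sum_{J\in\cD_k}x_J\Lambda_J.
\]
Let $\mu=\sum_k\mu_k$, $\varphi=\sum_k\varphi_k$ and $y_k^2=\sum_{J\in\cD_k}x_J^2$. Then
\[
\Var\Big(\sum_Jx_JZ_J\Big)=\frac12\int_\R|\hat\mu(\xi)|^2|\xi|^{-1-2H}\dd\xi,\qquad\int\varphi\dd\mu=\sum_ky_k^2.
\]
The function $A_k(\zeta)=|\sum_{J\in\cD_k}x_Je^{i2^ka_J\zeta}|$ is $2\pi$-periodic with mean square $y_k^2$, and
\[
|\hat\mu_k(2^k\zeta)|\le C2^{kH}\min(1,\zeta^2)A_k(\zeta),\qquad|\hat\varphi_k(2^k\zeta)|\le C2^{-k(H+1)}\min(1,\zeta^{-2})A_k(\zeta).
\]
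Integrating period by period, we obtain for $\nu\in(0,1)$
\[
\int|\hat\mu_k|^2|\xi|^{-1-2\nu}\dd\xi\le C2^{2k(H-\nu)}y_k^2,\qquad\int|\hat\varphi_k|^2|\xi|^{1+2\nu}\dd\xi\le C2^{2k(\nu-H)}y_k^2,
\]
with $C$ locally bounded in $\nu$. Let $\varepsilon=\frac12\min(H,1-H)$. The Cauchy--Schwarz inequality, with $\nu=H-\varepsilon$ for one factor and $\nu=H+\varepsilon$ for the other, gives
\[
\int|\hat\mu_j\hat\mu_k|\,|\xi|^{-1-2H}\dd\xi+\int|\hat\varphi_j\hat\varphi_k|\,|\xi|^{1+2H}\dd\xi\le C2^{-\varepsilon|j-k|}y_jy_k.
\]
Summing over $j,k$ proves the upper bound in \eqref{eq:riesz}. It also shows that $\int|\hat\varphi|^2|\xi|^{1+2H}\dd\xi\le C\sum_ky_k^2$. By Fourier inversion,
\[
\sum_ky_k^2\le\frac1{2\pi}\int|\hat\mu\hat\varphi|\dd\xi\le C\,\Var\Big(\sum_Jx_JZ_J\Big)^{1/2}\Big(\sum_ky_k^2\Big)^{1/2},
\]
which is the lower bound.
\end{proof}

\begin{theorem}\label{thm:fbm}
Consider the jointly continuous version of the field \eqref{eq:fbm}. Almost surely, for every $H\in(0,1)$, the bridge $X^H$ has a unique welding $f^H$. It induces a homeomorphism from the tree coded by $X^H$ onto a planar dendrite, and this homeomorphism and its inverse are H\"older continuous. The dendrite bounds a H\"older domain, and its set of biaccessible angles has Hausdorff dimension $H$. The map $(H,z)\mapsto f^H(z)$ is continuous.
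\end{theorem}

\begin{proof}
For $H,H'$ in a compact subinterval of $(0,1)$ and $t\in[0,1]$,
\[
\E|B^H_t-B^{H'}_t|^2\le\int_0^\infty\min(4,\xi^2)\,|\xi^{-H}-\xi^{-H'}|^2\,\frac{\mathrm d\xi}\xi\le C|H-H'|^2.
\]
Together with Lemma \ref{lem:fbm}, this verifies Assumption \ref{ass:family} on each such interval. Now apply Theorem \ref{thm:main}.
\end{proof}

\subsection{Examples and true trees}

\begin{example}
The Brownian bridge codes the continuum random tree, since rotating the circle to its minimum turns it into a Brownian excursion \cite{Ver79}. Let $X^\theta$, $\theta\in\R$, be the stationary solution of
\[
\partial_\theta X=\tfrac12\partial_t^2X+\dot W,\qquad X^\theta_0=X^\theta_1=0,
\]
where $\dot W$ is space-time white noise. Each $X^\theta$ is a Brownian bridge, and $\E|X_t^\theta-X_t^{\theta'}|^2\le C|\theta-\theta'|^{1/2}$. By Theorem \ref{thm:main}, the welding almost surely exists and is unique at every time $\theta$, and it varies continuously. The same holds for the stationary Ornstein--Uhlenbeck process over $X^H$, whose covariance is $e^{-|\theta-\theta'|}\E[X^H_sX^H_t]$, for any $H\in(0,1)$.
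\end{example}

\begin{example}
Let $g$ be any deterministic $H$-H\"older function on $\T$ with $g(0)=0$. Its coefficients in \eqref{eq:schauder} are bounded. Hence, almost surely, $g+\sigma X^H$ has a unique welding for every $\sigma>0$, whether or not $g$ has one.
\end{example}

A closed walk with steps $\pm1$, interpolated linearly with equal time steps on $\T$, is a polygon that codes a finite plane tree. By the proof of Lemma \ref{lem:polygon}, its welding is the Riemann map onto the complement of the normalized true form of that tree. Multiplying the walk by a positive constant does not change the welding.

\begin{corollary}\label{cor:true}
Let $P_n$ be rescaled random closed walks of this kind. Assume that $P_n$ converges in law in $C(\T)$ to a positive multiple of $X^H$, and that $[P_n]_\eta$ is tight for some $\eta>0$. Then the weldings of $P_n$ converge in law to $f^H$ for the uniform distance. In particular, the true trees converge in law to $\gamma^H(\T)$ for the Hausdorff distance.
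\end{corollary}

\begin{proof}
Every subsequence has a further subsequence along which $(P_n,[P_n]_\eta)$ converges in law. By Skorokhod's theorem, we may assume that it converges almost surely. The limit of $P_n$ almost surely satisfies \eqref{eq:crit}, so Theorem \ref{thm:criterion}(ii) applies.
\end{proof}

For uniform plane trees, convergence of the true forms is due to Lin and Rohde \cite{LR18}. We close with a model that has long memory.

\begin{example}
Let $H>\frac12$, let $B$ be a standard fractional Brownian motion, and let $S_k=\sum_{j=1}^k\sgn(B_j-B_{j-1})$. The finite-dimensional distributions of $n^{-H}S_{\lfloor nt\rfloor}$ converge to those of $\sqrt{2/\pi}\,B_t$ \cite{Taq75}. If two increments of $B$ have correlation $\rho\ge0$, their signs have covariance $\frac2\pi\arcsin\rho\le\rho$. Hence $\E|S_k-S_l|^2\le|k-l|^{2H}$. By Kolmogorov's theorem, the rescaled linear interpolations have tight $\eta$-H\"older seminorms for $\eta<H-\frac12$.

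Close the walk $S_0,\dots,S_n$ by inserting a step $-\sgn S_n$ after the $k$-th step whenever $\lfloor k|S_n|/n\rfloor$ increases. Let $P_n$ be the resulting closed walk, multiplied by $n^{-H}$. It differs from the linear interpolation of $k/n\mapsto n^{-H}(S_k-kS_n/n)$ by a function of size $O(n^{-H})$ with slopes $O(n^{1-H})$. This difference tends to zero in $\eta$-H\"older norm. By Corollary \ref{cor:true}, the true trees coded by these walks converge in law to $\gamma^H(\T)$.
\end{example}

\end{document}
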